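\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{On analytic families of overconvergent isocrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[subsection]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{situation}[thm]{Situation}
\numberwithin{equation}{thm}

\def\OK{\mathcal{V}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\X{\mathfrak{X}}
\def\ZZ{\mathfrak{Z}}
\def\B{\mathfrak{B}}
\def\m{\mathfrak{m}}
\def\a{\mathfrak{a}}
\def\KX{\mathbb{K}}
\def\Ohat{\widehat{\mathcal{O}}}
\def\Hrig{H^1_{\mathrm{rig}}}
\def\End{\operatorname{End}}
\def\Mat{\operatorname{Mat}}
\def\Spm{\operatorname{Spm}}
\def\ov#1{\overline{#1}}

\begin{document}

\begin{abstract}
The extension theorems of Kedlaya, Shiho and Kasaura describe overconvergent isocrystals of suitable monodromy by log connections subject to a convergence condition. We determine the directions in which convergence survives analytic deformation. Let $E$ be an absolutely irreducible overconvergent $F$-isocrystal on a curve over a finite field, with arbitrary ramification. Among the analytic families of overconvergent isocrystals through $E$ with reduced base, there is one from which all the others are formally induced. It is smooth, and its tangent space is the part of $\Hrig(\End E)$ of slopes at most $0$. No Frobenius structure is assumed on the other members. A similar result holds in any dimension for unipotent monodromy on liftable varieties. We also show that every family of convergent isocrystals on a proper curve is isotropic for the Atiyah--Bott form.
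\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $K$ be a finite extension of $\mathbb{Q}_p$, with valuation ring $\OK$ and residue field $k$ of cardinality $q$.

Kedlaya showed in \cite{Ked} that an overconvergent isocrystal with unipotent monodromy extends to a convergent log isocrystal. Shiho allowed more general exponents in \cite{Shi}, and Kasaura treated log smooth varieties in \cite{Kas}. These theorems are modelled on Deligne's canonical extension \cite{Del}, but there is an essential difference. Over $\mathbb{C}$, every log connection gives a local system. Over $K$, only the convergent ones give isocrystals. To decide which connections are convergent is the accessory parameter problem of Dwork (see \cite{Beu}).

We recall the approach through moduli. Deligne proposed in \cite{Del2} to let Frobenius act on an open part of the $p$-adic moduli space of connections. Katsigianni studied the case of rank one in \cite{Kat}. Moduli of isocrystals of higher rank are studied in \cite{OS} and \cite{Lef}, the latter with a view to the fixed points of Frobenius. These fixed points are the $F$-isocrystals. A convergent connection need not be periodic under Frobenius, however, and convergent connections can move continuously.

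In this paper, we determine how they move near an $F$-isocrystal. Let $E$ be an absolutely irreducible overconvergent $F$-isocrystal on a curve $X$. We prove that \emph{a class in $\Hrig(X,\End E)$ is tangent to a family of overconvergent isocrystals over a disk if and only if its Frobenius slopes are at most $0$}. More precisely, let $R$ be the deformation ring of the isocrystal underlying $E$, and let $R^\flat$ be its quotient by the functions of positive slope. Every analytic family through $E$ with reduced base is formally induced from $R^\flat$, and $R^\flat$ is itself realized by an analytic family (Theorem \ref{main}). There is no condition on ramification. The same holds in any dimension if $X$ has a liftable projective normal crossing compactification along which $E$ is unipotent.

The restriction on slopes cannot be seen at any finite order, because every infinitesimal deformation of $E$ is overconvergent. It comes from the growth of solutions. By an estimate of Dwork and Robba, all the truncations of an analytic family have logarithmic growth of one fixed order. On the other hand, we deduce from results of Chiarellotto and Tsuzuki that the order of growth is unbounded in a direction of positive slope. For the converse, we construct a family together with all its Frobenius antecedents.

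For a family which contains no $F$-isocrystal, slopes are not available. On a proper curve we still prove that the family is isotropic, so that it has at most half the dimension of the moduli space (Theorem \ref{isotropy}).

The use of Frobenius eigenvalues on a deformation ring is familiar in the $\ell$-adic theory, for instance from \cite{Lit}, where weights take the place of slopes. Our constructions of families follow the usual methods for invariant manifolds (cf.\ \cite{Glo}), with Dwork's operator $\psi$ as the linear part. The scaling of the symplectic form by Frobenius belongs to the picture of \cite{Del2}.

The paper is arranged as follows. In Section 1, we define families in \S 1.1 and bound their logarithmic growth in \S 1.2. In Section 2, we introduce $R^\flat$ in \S 2.1 and prove the restriction on slopes in \S 2.2. In Section 3, we construct families on affine curves in \S 3.1 and treat log isocrystals in \S 3.2. Isotropy is proved in \S 3.3, and the main theorem is assembled in \S 3.4.

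\subsection{Conventions}
\begin{enumerate}
\item We normalize $|p|=p^{-1}$. The \textit{slope} of $\alpha\in\ov K^\times$ is the number $a$ with $|\alpha|=q^{-a}$. For a finite dimensional $K$-space $H$ with an automorphism, $H_a$ is the summand on which the eigenvalues have slope $a$. We define $H_{\le0}$ and $H_{>0}$ similarly.
\item $F$ is the $q$-power Frobenius, so that $F^*$ is $K$-linear. An \textit{$F$-isocrystal} is an isocrystal $E$ with an isomorphism $\Phi\colon F^*E\to E$. It is \textit{absolutely irreducible} if the underlying isocrystal is irreducible over every finite extension of $K$.
\item We allow ourselves to replace $K$ by a finite extension, and accordingly $F$ by a power. This does not change slopes.
\item Points of rigid spaces are closed points.
\end{enumerate}

\section{Preliminaries}
\subsection{Families}

\begin{situation}\label{sit}
Let $\X$ be a smooth projective $\OK$-scheme with geometrically connected fibers of positive dimension. Let $\ZZ\subseteq\X$ be a relative simple normal crossing divisor, possibly empty, and put $X=(\X\setminus\ZZ)_k$. Let $E$ be an absolutely irreducible overconvergent $F$-isocrystal of rank $r$ on $X$. We assume one of the following:
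\begin{enumerate}
\item[(A)] $X$ is an affine curve.
\item[(B)] $E$ has unipotent monodromy along $\ZZ_k$.
\end{enumerate}
\end{situation}

Curves can be lifted, and proper curves fall under (B). So every smooth geometrically connected curve is covered. By a strict neighborhood we mean one of the tube of $X$ in $\X_K^{\mathrm{an}}$.

\begin{defn}
Let $S$ be an affinoid space over $K$. A \textit{family of overconvergent isocrystals on $X$ over $S$} is a vector bundle $\F$ on $V\times S$, for some strict neighborhood $V$, with an integrable connection relative to $S$, such that $\F_s$ is overconvergent for every point $s$. A family \textit{through $E$} has in addition a point $s\in S(K)$ and an isomorphism $\F_s\cong E$.
\end{defn}

Overconvergence is stable under extensions. Hence the truncations $\F/\m_s^n\F$ are overconvergent isocrystals.

\subsection{Logarithmic growth}

In this subsection $X$ is a curve. Let $\KX$ be the completion of the function field of $\X_K$ for the Gauss norm. Choose an \'etale coordinate $t$ at the generic point of $\X_k$ and put $\partial=d/dt$. An overconvergent isocrystal $N$ gives a differential module $N_\KX$ over $\KX$. Fix a basis, and let $G_n$ be the matrix giving its image under $\partial^n/n!$.

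\begin{defn}
For $\delta\ge0$, we say that $N$ has \textit{growth at most $\delta$} if $|G_n|=O(n^\delta)$.
\end{defn}

\begin{lem}\label{growth}
This condition is independent of the basis. It is stable under subquotients, finite direct sums and $F^*$.
\end{lem}
\begin{proof}
The operators $\partial^n/n!$ have norm at most $1$ on $\KX$. By the Leibniz rule, the condition says that their norms on $N_\KX$ are $O(n^\delta)$. This gives everything except stability under $F^*$.

Put $Y=\sum G_nu^n$, and let $|\cdot|_\rho$ be the Gauss norm of radius $\rho<1$ in $u$. The condition is equivalent to $|Y|_\rho=O((1-\rho)^{-\delta})$. For a lift $F$ of Frobenius, the series attached to $F^*N$ is $\sum F(G_n)w^n$, where $w=\sum_{i\ge1}\partial^i(F(t))u^i/i!$. Since $|w|_\rho\le\rho$, its norm is at most $|Y|_\rho$.
\end{proof}

\begin{thm}[Dwork--Robba \cite{DR}; see Chapter IV of \cite{DGS}]\label{DR}
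For an overconvergent isocrystal of rank $r$ and $n\ge1$,
\[|G_n|\le c\,n^{r-1}\max_{0\le i<r}|G_i|,\]
where $c$ depends only on $r$ and $p$.
\end{thm}

\begin{prop}\label{uniform}
Let $\F$ be a family of rank $r$ over a reduced affinoid $S=\Spm B$, and let $s\in S(K)$. After shrinking $S$ around $s$, the module induced over $\KX\widehat\otimes_KB$ is free, and its matrices satisfy $|G_n|=O(n^{r-1})$. In particular, every $\F/\m_s^j\F$ has growth at most $r-1$.
\end{prop}
\begin{proof}
Lift a basis from the fiber at $s$. In the Berkovich spectrum of $\KX\widehat\otimes B$, the locus where the lift is not a basis is compact, and its image in the spectrum of $B$ omits $s$. So we obtain a basis by shrinking $S$.

Choose an orthonormal basis $(e_\alpha)$ of $\KX$ over $K$. As $X$ is geometrically integral, it remains orthonormal after finite extension of $K$. For $g=\sum e_\alpha\otimes b_\alpha$ we therefore have
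\[\sup_{s'\in S}|g(s')|=\max_\alpha|b_\alpha|_{\mathrm{sup}}.\]
Since $B$ is reduced, this is equivalent to the Banach norm of $g$. Now apply Theorem \ref{DR} at every point $s'$. The last assertion follows from the continuity of $B\to B/\m_s^j$.
\end{proof}

Note that the exponent is independent of $j$, although the rank of the truncation is not.

For a nonzero overconvergent $F$-isocrystal $N$, let $\lambda_{\max}(N)$ and $\lambda_{\min}(N)$ be its largest and smallest generic slopes. One calls $N$ \textit{pure of bounded quotient} if the largest quotient of $N_\KX$ of growth $0$ has only one Frobenius slope.

\begin{thm}\label{PBQ}
Let $N\ne0$ be an overconvergent $F$-isocrystal on the curve $X$.
\begin{enumerate}
\item \textup{(Chiarellotto--Tsuzuki \cite{CT})} If $N$ is pure of bounded quotient and has growth at most $\delta$, then $\lambda_{\max}(N)-\lambda_{\min}(N)\le\delta$.
\item \textup{(Tsuzuki \cite{Tsu})} There is an overconvergent sub-$F$-isocrystal $P\subseteq N$ which is pure of bounded quotient and such that all generic slopes of $N/P$ are less than $\lambda_{\max}(N)$.
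\end{enumerate}
\end{thm}

Part (1) is contained in the comparison of the log-growth filtration with the slope filtration at the generic point. The object $P$ in (2) is the first step of Tsuzuki's PBQ filtration.

\section{Deformation rings}
\subsection{Slopes}

We work in Situation \ref{sit}. Put $H=\Hrig(X,\End E)=\operatorname{Ext}^1(E,E)$, where extensions are taken without Frobenius structure. This space is finite dimensional \cite{Ked2}, and Frobenius acts bijectively on it.

Let $\Lambda$ be an Artin local $K$-algebra with residue field $K$. A \textit{deformation} of $E$ over $\Lambda$ is an overconvergent isocrystal with a flat $\Lambda$-action and an identification of its reduction with $E$. Since $E$ has only scalar endomorphisms, Schlessinger's criterion gives a universal deformation $\E$ over a complete Noetherian local $K$-algebra $(R,\m)$ with tangent space $H$. A family through $E$ over $(S,s)$ gives a \textit{classifying map} $R\to\Ohat_{S,s}$.

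By means of $\Phi$, the functor $F^*$ acts on deformations. This defines $\varphi\colon R\to R$ with
\[F^*\E\cong\E\otimes_{R,\varphi}R.\]
The action of $\varphi$ on $\m/\m^2$ is the transpose of Frobenius on $H$. Thus $\varphi$ is surjective, hence an automorphism. For an open ideal $J$ we get an isomorphism of isocrystals
\[F^*(\E/J\E)\cong\E/\varphi^{-1}(J)\E.\]
If $J$ is $\varphi$-stable, this is a Frobenius structure on $\E/J\E$. On the graded object $\operatorname{gr}_\m(R/J)\otimes_KE$ it is $\varphi^{-1}\otimes\Phi$.

\begin{defn}
Put $R_a=\varprojlim_n(R/\m^n)_a$, so that $R_aR_b\subseteq R_{a+b}$. Let $I$ be the ideal generated by the $R_a$ with $a>0$, and put $R^\flat=R/I$.
\end{defn}

\begin{rem}\label{generators}
The tangent space of $R^\flat$ is $H_{\le0}$. A product of homogeneous elements has positive slope only if one of the factors does. Hence $R_a\cap\m^2\subseteq\m I$ for $a>0$, and $I$ is generated by homogeneous lifts of a basis of $(\m/\m^2)_{>0}$. In particular, $R^\flat$ is a power series ring if $R$ is.
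\end{rem}

\begin{lem}\label{sub}
For an open ideal $J\subseteq\m$, every proper subisocrystal of $\E/J\E$ is contained in $\m\E/J\E$.
\end{lem}
\begin{proof}
Put $\Lambda=R/J$. We may assume that $X(k)\ne\emptyset$, so that overconvergent isocrystals are representations of an affine group scheme $G$ over $K$. Let $\mathcal A\subseteq\Mat_r(\Lambda)$ be the image of the $K$-algebra dual to $\mathcal O(G)$, acting on the fiber of $\E/J\E$. By absolute irreducibility, $\mathcal A$ maps onto $\Mat_r(K)$, with nilpotent kernel. Lift the matrix units to $\mathcal A$. In the basis which they define, $\mathcal A=\Mat_r(\Lambda')$ for a subalgebra $\Lambda'\subseteq\Lambda$.

The deformation is thus defined over $\Lambda'$. By universality, the surjection $R\to\Lambda$ factors through $\Lambda'$, so $\Lambda'=\Lambda$. Subisocrystals therefore correspond to $\Mat_r(\Lambda)$-submodules of $\Lambda^r$, that is, to ideals of $\Lambda$.
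\end{proof}

\subsection{Growth of deformations}

In this subsection $X$ is a curve. We call an open ideal $J$ \textit{moderate} if $\E/J\E$ has growth at most $r-1$. By Lemma \ref{growth}, moderate ideals are stable under enlargement, finite intersection and $\varphi^{-1}$.

\begin{lem}\label{bound}
Let $J\subseteq\m$ be a moderate $\varphi$-stable ideal. If all slopes of $R/J$ are nonnegative, then they are at most $r-1$.
\end{lem}
\begin{proof}
The generic slopes of $N=\E/J\E$ are the numbers $\mu-a$, where $\mu$ is a generic slope of $E$ and $a$ is a slope of $R/J$. So $\lambda_{\max}(N)=\lambda_{\max}(E)$.

Take $P$ as in Theorem \ref{PBQ}(2). If $P\ne N$, then $N/P$ maps onto $E$ by Lemma \ref{sub}, which contradicts the condition on the slopes of $N/P$. Hence $N$ is pure of bounded quotient. For any slope $a$ of $R/J$, Theorem \ref{PBQ}(1) gives
\[a\le\lambda_{\max}(N)-\lambda_{\min}(N)\le r-1.\qedhere\]
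\end{proof}

The next proposition is the key step.

\begin{prop}\label{necessary}
For a family $\F$ through $E$ over a reduced affinoid, the classifying map $f\colon R\to\Ohat_{S,s}$ factors through $R^\flat$.
\end{prop}
\begin{proof}
First we pass to a Frobenius stable quotient. Put $J_n=f^{-1}(\m_s^n)$. By flatness, $\E/J_n\E$ embeds in $\F/\m_s^n\F$. So $J_n$ is moderate by Proposition \ref{uniform}. The ideals $\varphi^{-i}(J_n)$ all contain $\m^n$. Hence
\[J_n'=\bigcap_{i\ge0}\varphi^{-i}(J_n)\]
is a finite intersection, and it is moderate and $\varphi$-stable. Put
\[J=\bigcap_nJ_n'=\bigcap_{i\ge0}\varphi^{-i}(\operatorname{Ker}f).\]
The ring $\Ohat_{S,s}$ is reduced because affinoid algebras are excellent. So $R'=R/J$ is reduced. By Chevalley's lemma, every open ideal containing $J$ contains some $J_n'$, and is therefore moderate.

Next we show that the slopes of $R'$ are bounded above. Let $\a$ be the $\varphi$-stable ideal generated by $J$ and the spaces $\m\cap R_a$ with $a\le0$. All slopes of $\m/(\a+\m^n)$ are positive, and so at most $r-1$ by Lemma \ref{bound}. Choose $\epsilon>0$ below all slopes of $\m/(\a+\m^2)$. The slopes of $(\a+\m^n)/(\a+\m^{n+1})$ are at least $n\epsilon$, so this space vanishes for large $n$. By Nakayama's lemma $R/\a$ is Artinian, and its slopes are at most $r-1$.

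The $R/\a$-module $\a^iR'/\a^{i+1}R'$ is generated by products of elements of nonpositive slope. Thus its slopes are also at most $r-1$. Since the $\a$-adic filtration is separated, $R_a$ has image zero in $R'$ for all $a>r-1$.

Finally, let $y\in R_a$ with $a>0$. Then $y^n\in R_{na}$ vanishes in $R'$ for large $n$. As $R'$ is reduced, $y\in J\subseteq\operatorname{Ker}f$.
\end{proof}

\section{Families of isocrystals}
\subsection{Construction on affine curves}

Assume (A). Choose a lift $F$ of Frobenius to the weak completion of $\X\setminus\ZZ$. There are arbitrarily small affinoid strict neighborhoods $V'\Subset V$ such that $F\colon V'\to V$ is finite flat of degree $q$. We take them so small that $E$ is defined on $V$, that $\Phi$ identifies $F^*E$ with $E$ on $V'$, and that the Banach space
\[\B=\Gamma(V',\End E\otimes\Omega^1)\]
maps onto $H$. Let
\[\psi=q^{-1}\operatorname{Tr}_F\colon\B\to\Gamma(V,\End E\otimes\Omega^1).\]
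Followed by restriction to $V'$, this is a compact operator on $\B$, which we also write $\psi$. It induces the inverse of Frobenius on $H$.

\begin{lem}\label{homotopy}
If $V$ is small enough, there is a continuous linear map $h\colon\B\to\Gamma(V',\End E)$ with $\nabla h\eta=\eta-F^*\psi\eta$.
\end{lem}
\begin{proof}
This is the homotopy of Monsky and Washnitzer. Since $F$ lifts Frobenius, $V'\times_VV'$ lies in a tube of some radius $\rho_0<1$ around the diagonal, where $\rho_0$ is independent of the small neighborhood $V$. On a boundary annulus with coordinate $t$, the radius is measured by $|t(y)/t(x)-1|$. Fix $\rho_0<\rho<1$. Shrink $V$ so that the parallel transport of $E$ converges on disks of radius $\rho$. Integration on these disks, in a horizontal basis, gives an analytic section $(x,y)\mapsto\int_y^x\eta\in\End E_x$ on the tube of radius $\rho_0$. It depends continuously on $\eta$. Take its normalized trace along $V'\times_VV'\to V'$:
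\[h\eta(x)=q^{-1}\sum_{F(y)=F(x)}\int_y^x\eta.\]
Where $F$ is \'etale, we differentiate along the local branches $y(x)$ and obtain $\eta-q^{-1}\sum y^*\eta$. Parallel transport of $F^*E$ between two points of a fiber of $F$ is the tautological identification, so the second term is $F^*\psi\eta$. The identity extends to all of $V'$ by density.
\end{proof}

\begin{prop}\label{affine}
In case (A), there is a family through $E$ over a polydisk whose classifying map induces $R^\flat\cong\Ohat_{S,0}$.
\end{prop}
\begin{proof}
By the Riesz theory of \cite{Ser}, there is a $\psi$-stable decomposition $\B=\B_1\oplus\B_2$ such that $\B_2$ is finite dimensional with eigenvalues of absolute value greater than $1$, and the powers of $\psi$ are bounded on $\B_1$. Here we use that, over $K$, a matrix with eigenvalues of absolute value $1$ has bounded powers. The image of $\B_2$ in $H$ lies in $H_{>0}$. So we can choose $v_1,\ldots,v_d\in\B_1$ whose classes form a basis of $H/H_{>0}$.

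Put $T=K\langle s_1,\ldots,s_d\rangle$ and $S=\Spm T$. A subscript $T$ denotes the completed tensor product with $T$. For small $\eta\in\B_T$, put $g=1+h\eta$ and define $\omega(\eta)\in\B_T$ by
\begin{equation}\label{gauge}
\nabla+\omega(\eta)=g^{-1}\circ(\nabla+F^*\psi\eta)\circ g.
\end{equation}
By Lemma \ref{homotopy}, $\omega(\eta)=\eta+Q(\eta)$, where $Q$ is a convergent series of terms of degree at least two in $\eta$, $h\eta$ and $F^*\psi\eta$. In particular, near $0$ we have
\begin{equation}\label{lip}
|Q(\eta)-Q(\eta')|\le C\max(|\eta|,|\eta'|)\,|\eta-\eta'|.
\end{equation}

We look for a bounded sequence $(\eta_n)_{n\ge0}$ with $\omega(\eta_{n+1})=\psi\eta_n$. Write $\eta=\eta^{(1)}+\eta^{(2)}$ for the decomposition above. The linear map
\[\mathcal L\colon\ell^\infty(\B_T)\to\B_{1,T}\times\ell^\infty(\B_T),\qquad
(\eta_n)\mapsto\bigl(\eta_0^{(1)},(\eta_{n+1}-\psi\eta_n)_n\bigr)\]
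has a bounded inverse. Indeed, the preimage of $(v,(c_n))$ is given by
\[\eta_n^{(1)}=\psi^nv+\sum_{i<n}\psi^{n-1-i}c_i^{(1)},\qquad
\eta_n^{(2)}=-\sum_{i\ge n}\psi^{n-1-i}c_i^{(2)}.\]
The first expression is bounded by the ultrametric inequality, and the second sum converges geometrically. For small $\varepsilon\in K^\times$, the contraction principle and (\ref{lip}) now give a small solution of
\[\mathcal L\bigl((\eta_n)\bigr)=\Bigl(\varepsilon\sum_is_iv_i,\ \bigl(-Q(\eta_{n+1})\bigr)_n\Bigr).\]
It vanishes at $s=0$, and $\eta_0\equiv\varepsilon\sum s_iv_i$ modulo $(s_1,\ldots,s_d)^2$.

Let $\F_n$ be the bundle $E$ on $V'\times S$ with the connection $\nabla+\omega(\eta_n)$. By (\ref{gauge}), $\F_n\cong F^*\F_{n+1}$ over a strict neighborhood. The forms $\omega(\eta_n)$ are bounded, so the Taylor series of all $\F_n$ converge on a tube of one fixed positive radius. Over a small strict neighborhood, $F$ maps the tube of radius $\rho$ into the tube of radius $\max(\rho^q,c\rho)$, with a constant $c<1$. Given $\rho<1$, the isomorphism $\F_0\cong(F^n)^*\F_n$ for large $n$ therefore shows that the Taylor series of $\F_0$ converges with radius $\rho$ over some strict neighborhood. Hence $\F_0$ is a family of overconvergent isocrystals through $E$.

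Its classifying map factors through $R^\flat$ by Proposition \ref{necessary}. It is injective on tangent spaces by the choice of the $v_i$. So $R^\flat\to K[[s_1,\ldots,s_d]]$ is surjective. It is bijective because $R^\flat$ has embedding dimension $d$.
\end{proof}

\subsection{Log isocrystals}

Assume (B). We use Kedlaya's extension theorem \cite[\S6.4]{Ked}, together with GAGA, in the following form. Overconvergent isocrystals on $X$ with unipotent monodromy are equivalent to convergent log connections on $(\X_K,\ZZ_K)$ with nilpotent residues. Among all log connections with nilpotent residues, the convergent ones are stable under subquotients and extensions.

Let $\ov E$ be the extension of $E$. It is absolutely irreducible, and $E$ and $\ov E$ have the same infinitesimal deformations.

\begin{prop}\label{lognecessary}
Proposition \ref{necessary} holds in case (B), in any dimension.
\end{prop}
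\begin{proof}
Cut $\X$ by successive smooth hypersurface sections transversal to the strata of $\ZZ$, until a relative curve remains. Let $C\subseteq X$ be the resulting curve, with one more point removed if this is needed to make it affine. Over $\mathbb C$, the fundamental group of the lifted open curve maps onto that of $\X\setminus\ZZ$, by the Zariski--Lefschetz theorem. By \cite{Del} and the equivalence above, $E|_C$ is absolutely irreducible and $H\to\Hrig(C,\End E|_C)$ is injective.

So the map $R_C\to R$ of deformation rings is surjective. It commutes with $\varphi$, and hence maps $(R_C)_a$ onto $R_a$. Now apply Proposition \ref{necessary} to the restriction of the family to $C$.
\end{proof}

\begin{prop}\label{logexistence}
In case (B), there is a family through $E$ whose classifying map induces $R^\flat\cong\Ohat_{S,s}$.
\end{prop}
\begin{proof}
Being absolutely irreducible, $\ov E$ defines a point $e$ of the moduli space $M$ of stable log connections \cite{Nit}, and $\Ohat_{M,e}=R$. A universal family exists on an \'etale neighborhood of $e$, hence on an analytic one.

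Fix $\rho<1$ greater than the absolute value of a uniformizer of $K$. The radius of convergence is lower semicontinuous, so the log Taylor series of the universal family converges with radius $\rho$ near $e$. Its pullbacks by local log lifts of Frobenius therefore glue. By relative GAGA, the result defines an analytic endomorphism of the germ $(M^{\mathrm{an}},e)$. Its completion is $\varphi$, so it has an inverse $U$.

Embed the germ in its tangent space $H=H_{\le0}\oplus H_{>0}$, with coordinates $(y,z)$, and extend $U$ to a germ on $H$. Then
\[U(y,z)=\bigl(Ay+a(y,z),\ Bz+b(y,z)\bigr),\]
where $a$ and $b$ vanish to order at least two. Choose the coordinates so that $|A|\le1$ and $|B^{-1}|<1$. Rescale them so that everything is defined on the unit polydisk, with $|a|,|b|\le1$. The operator
\[\gamma\mapsto B^{-1}\Bigl(\gamma\bigl(Ay+a(y,\gamma(y))\bigr)-b(y,\gamma(y))\Bigr)\]
is a contraction of the set of $H_{>0}$-valued series $\gamma(y)$ in the Tate algebra which have norm at most $1$ and vanish to order at least two. The graph of its fixed point $\gamma$ is mapped into itself by $U$. Let $S$ be the intersection of this graph with $M^{\mathrm{an}}$, and put $s=e$.

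The connection at a point $x\in S$ is the $n$-th Frobenius pullback of the connection at $U^n(x)\in S$, whose radius is at least $\rho$. As in Proposition \ref{affine}, it is convergent. So we obtain a family of overconvergent isocrystals over $S$.

Finally, $\Ohat_{S,s}=R/I'$, where $I'$ is the $\varphi$-stable ideal generated by the components of $z-\gamma(y)$. The slopes of $R/I'$ are nonpositive, so $I\subseteq I'$. On these generators, modulo $\m I'$, the map $\varphi$ acts by $B^{-1}$. Thus $I'/\m I'$ has positive slopes, and $I'\subseteq I$ by Nakayama's lemma.
\end{proof}

\subsection{Isotropy}

In this subsection $X$ is a proper curve, and no $F$-isocrystal is given. For a connection $N$ on $\X_K$, the Atiyah--Bott form
\[\langle\kappa,\kappa'\rangle=\int_X\operatorname{tr}(\kappa\cup\kappa')\]
is a perfect alternating pairing on $H^1_{\mathrm{dR}}(\X_K,\End N)$.

\begin{thm}\label{isotropy}
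Let $\F$ be a family of convergent isocrystals on $X$ over a smooth affinoid $S$. At every point $s$, the image of the Kodaira--Spencer map
\[T_sS\to H^1_{\mathrm{dR}}(\End\F_s)\]
is isotropic. In particular, it has at most half the dimension of the target.
\end{thm}
\begin{proof}
We may assume that $S$ is a unit polydisk centered at $s$ on which Proposition \ref{uniform} holds. Let $L$ be the completion of its function field for the Gauss norm. It is discretely valued, and the coordinate derivations $\partial_i$ of $S$ preserve its valuation ring $\mathcal O_L$. By Proposition \ref{uniform}, $\F_L$ is a convergent connection on $\X_L$.

For any convergent connection $N$ on $\X_L$, base change by $1+\varepsilon\partial_i\colon L\to L[\varepsilon]/(\varepsilon^2)$ gives a first order deformation. Let $\kappa_i(N)\in H^1_{\mathrm{dR}}(\X_L,\End N)$ be its class, and put
\[w_{ij}(N)=\langle\kappa_i(N),\kappa_j(N)\rangle\in L.\]
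We prove three facts.

First, $w_{ij}(N)\in\mathcal O_L$. By convergence, the iterates of a local coordinate derivation of $\X$ are bounded on $N$. So any coherent lattice generates a coherent lattice stable under the connection. Its reflexive hull is a vector bundle with connection on the regular surface $\X_{\mathcal O_L}$. The classes $\kappa_i(N)$ and their pairing are then defined over $\mathcal O_L$.

Second, $w_{ij}(F^*N)=q\,w_{ij}(N)$, where $F^*$ is extended $L$-linearly. Local lifts of $F$ are defined over $\OK$, so $\kappa_i(F^*N)=F^*\kappa_i(N)$. Moreover $F^*$ is multiplication by $q$ on $H^2_{\mathrm{dR}}(\X_L)$.

Third, $N\cong F^*N'$ for a convergent $N'$. This is Frobenius descent (cf.\ \cite{Ogu}), and the proof does not need a perfect residue field. Let $W$ be the generic fiber of a formal affine open with a lift $F$. The map $F\colon W\to W$ is finite flat, and $W\times_{F,W,F}W$ lies in the tube of the diagonal. So the Taylor isomorphism of $N$ is a descent datum for $F$. The tube is its own inverse image under $F\times F$, so the Taylor isomorphism descends too. Thus $F^*$ is locally an equivalence, and the local antecedents glue.

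Together these give $w_{ij}(\F_L)\in\bigcap_nq^n\mathcal O_L=0$. But $w_{ij}(\F_L)$ is the image in $L$ of the analytic function on $S$ obtained by pairing the Kodaira--Spencer classes of $\partial_i$ and $\partial_j$. That function therefore vanishes.
\end{proof}

\subsection{The largest family}

We can now state our main result.

\begin{thm}\label{main}
In Situation \ref{sit}, the following hold.
\begin{enumerate}
\item For every family of overconvergent isocrystals through $E$ over a reduced affinoid, the classifying map factors through $R^\flat$.
\item There is a family through $E$ whose classifying map induces an isomorphism $R^\flat\cong\Ohat_{S,s}$.
\item If $X$ is a curve, then $R^\flat$ is a power series ring in $\dim\Hrig(X,\End E)_{\le0}$ variables. A class in $\Hrig(X,\End E)$ is tangent to a family over a disk if and only if it lies in $\Hrig(X,\End E)_{\le0}$.
\end{enumerate}
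\end{thm}
\begin{proof}
Part (1) is given by Propositions \ref{necessary} and \ref{lognecessary}, and part (2) by Propositions \ref{affine} and \ref{logexistence}. On an affine curve, $R^\flat$ is a power series ring by Proposition \ref{affine}. On a proper curve, the moduli space of irreducible connections is smooth, so the same holds by Remark \ref{generators}. The rest of (3) follows from (1) and (2).
\end{proof}

\begin{rem}
Suppose that $X$ is proper and $E$ is unit-root. Then the slopes of $H$ are nonnegative, so $R^\flat$ has only the slope $0$. The universal deformation over each $R^\flat/\m^n$ is thus a unit-root $F$-isocrystal. By \cite{Cre}, it comes from a $p$-adic representation of $\pi_1(X)$. So every reduced analytic family of convergent isocrystals through $E$ is formally induced from representations of the fundamental group.
\end{rem}

\begin{rem}
We give an example. Let $p\ne5$, let $X$ be the modular curve $Y_1(5)$ over $\mathbb F_p$, and let $E$ be the relative $H^1$ of the universal elliptic curve. Then $X$ is the complement of four geometric points in $\mathbb P^1$, and $E$ corresponds to Ap\'ery's equation for $\zeta(2)$. Write
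\[\eta(\tau)^4\eta(5\tau)^4=\sum_{n\ge1}a_ne^{2\pi in\tau}\]
for the unique normalized cusp form of weight $4$ on $\Gamma_1(5)$.

We have $\End E=\mathcal O\oplus\operatorname{Sym}^2E(1)$. The first summand contributes the slope $1$ to $H$, and the cusps contribute the slope $2$ to the cohomology of the second. The two remaining eigenvalues are $\alpha/p$ and $\beta/p$, where $\alpha$ and $\beta$ are the roots of $x^2-a_px+p^3$ (see \cite{Sch}). Hence the largest family through $E$ is a curve if $p^2\nmid a_p$, and a point otherwise. Now $a_2=-4$, $a_3=2$, and $|a_p|_{\mathbb R}\le2p^{3/2}<p^2$ for $p\ge7$. So $E$ does not move when $p=2$, and for odd $p\ne5$ it moves exactly when $a_p\ne0$.
\end{rem}

\begin{rem}
Our results concern analytic families, and give no test for the convergence of a single connection. In dimension at least two, Theorem \ref{main} is proved only under (B). For families containing no $F$-isocrystal, we prove only Theorem \ref{isotropy}.
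\end{rem}

\end{document}
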